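# Fully local string comparison with logarithmic query time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x$ and $y$ be strings of lengths $m$ and $n$, and put $N=mn$. After $O(N\log N)$ deterministic preprocessing, the longest common subsequence (LCS) length or edit distance of any substring of $x$ and any substring of $y$ can be returned in $O(\log N)$ time. After $O(N^{1+\varepsilon})$ preprocessing, it can be returned in constant time. Previous oracles lost a superpolylogarithmic factor in size or in query time. We also give an oracle with strongly subquadratic size and strongly sublinear query time. For large edit costs we prove an unconditional lower bound, which rules out exact distance oracles for planar graphs with near-linear size and constant query time.

## 1. Introduction

Krusche and Tiskin [KT09] describe semi-local comparison as "an intermediate step towards fully-local string comparison, in which all pairs of substrings of the input strings are compared". We show that their transposition networks solve the fully local problem at the cost of one logarithmic factor over the textbook dynamic program.

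An *alignment oracle* preprocesses $x$ and $y$ and then returns the LCS length or edit distance of any two given substrings. Upper bounds are for the word RAM with $\Theta(\log N)$-bit words. In the table, $\ell$ is the total length of the queried substrings and $\tilde O$ hides polylogarithmic factors.

| Source | Preprocessing | Words | Query |
|---|---|---|---|
| Sakai [S19] | $O(N)$ | $O(N)$ | $O(m+n)$ |
| Sakai [S22] | $O(N)$ | $O(N)$ | $O(\sqrt\ell\log^{1+\varepsilon}\ell)$ |
| Charalampopoulos, Gawrychowski, Mozes, Weimann [CGMW21] | $N^{1+o(1)}$ | $N^{1+o(1)}$ | $\log^{2+o(1)}N$ |
| [CGMW21] | $N^{1+o(1)}$ | $N\log^{2+o(1)}N$ | $N^{o(1)}$ |
| [CGMW21], $t\ge N^{1/4}$ | $\tilde O(N)$ | $\tilde O(N/t+m+n)$ | $\tilde O(\sqrt N+t^2)$ |
| **Theorem 1** | $O(N\log N)$ | $O(N\log N)$ | $O(\log N)$ |
| **Theorem 1** | $O(N^{1+\varepsilon})$ | $O(N^{1+\varepsilon})$ | $O(1)$ |
| **Theorem 2** | $O(N\log N)$ | $O((N/t)\log N)$ | $\tilde O(t^2)$ |

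The first two oracles of [CGMW21] allow arbitrary weights. Like the best planar distance oracles [LP21, MP26], they use Voronoi diagrams. With $h$ levels of recursion they pay a factor $N^{1/h}$ in space and $2^h$ in query time, so one of the two overheads is at least $2^{\sqrt{\log N}}$. For constant query time, the best known size for unweighted undirected planar graphs is $O(N^{3/2+\varepsilon})$ [FMW21, FMW26].

### Results

**Theorem 1.** For every $2\le b\le N$, an alignment oracle for LCS or edit distance with query time $O(\log_bN)$ can be built deterministically in $O(bN\log_bN)$ time and space.

**Theorem 2.** For every $1\le t\le\min(m,n)$, an alignment oracle with $O((N/t)\log N)$ words and query time $O(t^2\log N+t\log^2N)$ can be built deterministically in $O(N\log N)$ time.

For $m=n$, Theorem 2 gives $O(n^2)$ words with $O(\log^3n)$ query time. It also gives $\tilde O(n^{2-\delta})$ words with $\tilde O(n^{2\delta})$ query time. Both theorems extend to integer edit costs in $[0,\nu]$, with $N$ replaced by $O(\nu^2N)$.

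Under the Strong Set Disjointness Conjecture, query time $q$ requires space $n^2/(q^2\log^{O(1)}n)$. Under SETH, preprocessing and one query cannot together take $O(n^{2-\varepsilon})$ time. See [CGMW21] for both facts. So, conditionally, Theorem 1 with $b=2$ has optimal size up to polylogarithmic factors and optimal preprocessing time up to $N^{o(1)}$.

**Theorem 3.** Consider deterministic data structures with $S\ge N$ cells of $w\ge\log_2N$ bits. Exact distance queries in planar graphs with at most $N$ vertices and positive integer weights $O(N^2)$ require
$$\Omega\!\left(\frac{\log N}{\log(Sw/N)}\right)$$
cell probes in the worst case. This holds for directed and for undirected graphs, even if one query vertex is on the outer face. It also holds for alignment oracles whose input includes a table of edit costs of this magnitude.

Thus size $\tilde O(N)$ forces $\Omega(\log N/\log\log N)$ query time. Whether planar graphs have exact oracles with linear space and constant query time has been called the "holy grail" of that area [CGMW19], and [FMW21] notes that no nontrivial lower bound was known. Theorem 3 answers the question negatively for weighted graphs. It needs large weights, so it does not prove that the query time of Theorem 1 is optimal for unit costs.

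Finally, the layout of our oracle, combined with a recent counting theorem [FMW26], gives the following.

**Theorem 4.** Connected simple unweighted undirected plane graphs with $N$ vertices and bounded face length have exact distance oracles with $O(bN\log_bN)$ words and $O(\log_bN)$ query time, for every $2\le b\le N$.

For Theorem 4 we claim only polynomial preprocessing time.

### Method and credit

A $k\times k$ block of the LCS table has $2^{2k}$ possible inputs. The Four Russians method [MP80] tabulates all of them, which limits $k$ to $O(\log N)$. However, as the starting point of the alignment ranges over the whole table, only $O(k^2)$ inputs occur. We show that the entire computation preceding a block can be replaced by a transposition network with $O(k^2)$ comparators. The network of a sub-block is obtained from that of its parent in linear time.

Counting boundary patterns goes back to Li and Parter [LP19], and [FMW21] uses patterns in a distance oracle. The quadratic count is related to the separated set systems of Leclerc and Zelevinsky [LZ98], as is the bound of [FMW26]. Lemma 1 below is the seaweed algorithm [T07, KT09] run backwards. The main new step is Lemma 2 and its recursive use.

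## 2. Restricting a transposition network

All intervals consist of integers. A *network* on $[l,r]$ has wires $l+1,\dots,r$ and a sequence of $L$ gates. Gate $s$ has a *level* $c_s$ with $l<c_s<r$, and is *active* or *idle*. An active gate at level $c$ sorts the bits on wires $c$ and $c+1$, putting the larger on wire $c+1$. An idle gate does nothing.

We describe the bits by a *profile* $h:[l,r]\to\mathbb Z$, where wire $e$ carries $h(e-1)-h(e)\in\{0,1\}$. An active gate at level $c$ performs
$$h(c)\leftarrow\min\{h(c-1),\,h(c+1)+1\}.\tag{1}$$
Hence gates commute with adding constants and with taking pointwise minima.

Let $V_a(e)=\max(a-e,0)$. This profile has ones exactly on the wires $\le a$.

A *source* is a pair $(s,a)\in[0,L]\times[l,r]$. Its output $H_{s,a}$ is the result of applying gates $s+1,\dots,L$ to $V_a$. Let $P_{s,a}$ be the set of wires carrying a one in this output. Then
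$$|P_{s,a}|=a-l,\qquad H_{s,a}(e)=|P_{s,a}\cap(e,r]|.$$

An active gate at level $a$ turns $V_a$ into $\min(V_{a-1}+1,V_{a+1})$. Every other gate fixes $V_a$. Therefore
$$H_{s-1,a}=\begin{cases}\min(H_{s,a-1}+1,\ H_{s,a+1})&\text{if gate $s$ is active and }c_s=a,\\ H_{s,a}&\text{otherwise.}\end{cases}\tag{2}$$

Call $(s,a)$ *canonical* if $s=L$ or $c_{s+1}=a$. There are $L+r-l+1$ canonical sources. Increasing $s$ until a source becomes canonical does not change its output.

The *backward run* of the network is the following sequence of permutations of the labels $l+1,\dots,r$. Let $\pi_L$ be the identity. If gate $s$ is active and $\pi_s(c_s)<\pi_s(c_s+1)$, obtain $\pi_{s-1}$ by exchanging these two entries. Otherwise let $\pi_{s-1}=\pi_s$.

**Lemma 1.** $P_{s,a}=\{\pi_s(l+1),\dots,\pi_s(a)\}$.

*Proof.* This holds for $s=L$. In passing from $s$ to $s-1$, neither side changes unless gate $s$ is active and $a=c_s$. In that case put $p=\pi_s(a)$ and $q=\pi_s(a+1)$. By induction and (2),
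$$H_{s-1,a}(e)=H_{s,a-1}(e)+\min\{1,\ [p>e]+[q>e]\}=H_{s,a-1}(e)+[\max(p,q)>e].$$
So $P_{s-1,a}=P_{s,a-1}\cup\{\max(p,q)\}$, as claimed. ∎

**Lemma 2 (restriction).** Let $\mathcal A$ be a network on $[l,r]$ with $L$ gates. Let $[l',r']\subseteq[l,r]$ and $k=r'-l'$. There is a network $\mathcal A'$ on $[l',r']$ with the following properties.

1. It has at most $\binom k2$ gates.
2. For every source $\sigma$ of $\mathcal A$ there are a canonical source $\varphi(\sigma)$ of $\mathcal A'$ and an integer $\omega(\sigma)$ such that
$$H^{\mathcal A}_\sigma=H^{\mathcal A'}_{\varphi(\sigma)}+\omega(\sigma)\quad\text{on }[l',r'].$$
3. If all gates of $\mathcal A$ have level below $l'+\kappa$, where $1\le\kappa\le k$, then so do all gates of $\mathcal A'$, and there are at most $\binom\kappa2$ of them.

The network $\mathcal A'$, together with $\varphi$ and $\omega$ on any $q$ given sources, can be computed in $O(L+r-l+q)$ time.

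*Proof.* Perform the backward run of $\mathcal A$. Let $\pi'$ be the subsequence of the current permutation formed by the labels in $(l',r']$, placed in positions $l'+1,\dots,r'$.

Initially $\pi'$ is the identity. It changes only when both exchanged labels lie in $(l',r']$. It then undergoes an exchange of two adjacent entries that were in increasing order, and we record an active gate at that position. Let $\mathcal A'$ consist of the recorded gates, in their original time order. Its backward run is exactly the sequence of values of $\pi'$.

Each recorded gate adds one inversion to $\pi'$, which proves property 1. Under the hypothesis of property 3, labels above $l'+\kappa$ never move. Only the first $\kappa$ entries of $\pi'$ are then permuted, which proves property 3.

For $\sigma=(s,a)$, let $s'$ be the number of recorded gates among the first $s$ gates of $\mathcal A$, and put
$$a'=l'+|P_{s,a}\cap(l',r']|,\qquad \omega(\sigma)=|P_{s,a}\cap(r',r]|.$$
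Lemma 1, applied to both networks, gives $P^{\mathcal A'}_{s',a'}=P_{s,a}\cap(l',r']$. Property 2 follows by taking $\varphi(\sigma)$ to be the canonical form of $(s',a')$.

During the run, maintain $a'$ and $\omega$ for every level $a$. Gate $s$ changes them only for $a=c_s$. Also maintain the most recently recorded gate at each level of $\mathcal A'$, which identifies the canonical form. After bucketing the given sources by time, each gate and each source costs $O(1)$. ∎

## 3. Proof of Theorem 1

### 3.1 Chains

Declare an arbitrary subset of the *cells* $[1,m]\times[1,n]$ to be *matches*, with a constant-time membership test. A *chain* is a sequence of cells that increases strictly in both coordinates. For cells $\alpha\le\beta$ (componentwise), let $\Lambda(\alpha,\beta)$ be the length of a longest chain of matches in the rectangle with corner cells $\alpha$ and $\beta$.

We build an oracle for $\Lambda$. LCS is the case in which $(i,j)$ is a match exactly when $x_i=y_j$.

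Edit distance reduces to this problem by a form of Tiskin's blow-up technique [T07]. Give cell $(i,j)$ the weight
$$w_{ij}=\max\{0,\ \mathrm{del}(x_i)+\mathrm{ins}(y_j)-\mathrm{sub}(x_i,y_j)\}.$$
The optimal alignment cost of two substrings is the cost of deleting one and inserting the other, minus the maximum weight of a chain in their rectangle. The first term comes from prefix sums.

If all $w_{ij}\le W$, replace cell $(i,j)$ by a $W\times W$ square whose matches are its first $w_{ij}$ diagonal cells. A weighted chain gives a chain of matches of the same value.

Conversely, cut a chain of matches into maximal runs in which consecutive elements come from original cells sharing a row or a column. Within a run, the index along the small diagonal strictly increases. So the length of a run is at most the weight of its last original cell. These last cells form a chain. The two optima are therefore equal in every original rectangle.

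### 3.2 A query is a run of one network

By symmetry and padding, assume that $m\le n$ are powers of two. Bisect the grid recursively into *boxes*, down to single cells. Split the columns if the box is wider than it is high, and otherwise split the rows. Write $B_0$ for the left or upper half of $B$, write $B_1$ for the other half, and let $|B|$ be the number of cells.

Order the cells by recursively listing $B_0$ before $B_1$. This order extends the componentwise order, and every box is contiguous in it.

Put $\lambda(i,j)=m-i+j$. As in [KT09], regard cell $(i,j)$ as a gate at level $\lambda(i,j)$, idle for a match and active otherwise. The ordered cells form a network on $[0,m+n]$.

**Lemma 3.** Let $\alpha=(i+1,j+1)\le\beta=(i',j')$. Apply to $V_{\lambda(\alpha)}$ all gates from $\alpha$ to $\beta$ inclusive. The resulting value at level $\lambda(\beta)$ is $(i'-i)-\Lambda(\alpha,\beta)$.

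*Proof.* Let $Q$ be the set of cells $\ge\alpha$. Note that two cells whose levels differ by at most one are comparable.

First, a processed cell $\gamma\notin Q$ changes nothing. It is incomparable with $\alpha$, so $\lambda(\gamma)\ne\lambda(\alpha)$. Earlier cells at levels $\lambda(\gamma)$ and $\lambda(\gamma)\pm1$ are $\le\gamma$, and so lie outside $Q$. By induction these three levels still hold their initial values, which the gate fixes.

Next define $F(p,q)=(p-i)-\Lambda(\alpha,(p,q))$ on $Q$, with boundary values $F(p,j)=p-i$ and $F(i,q)=0$. The boundary values agree with $V_{\lambda(\alpha)}$ at the corresponding levels. The usual chain recurrence reads
$$F(p,q)=\begin{cases}F(p-1,q-1)&\text{at a match,}\\ \min\{F(p,q-1),\,F(p-1,q)+1\}&\text{otherwise.}\end{cases}$$

Consider a cell $(p,q)\in Q$ at level $c$. By induction, just before it is processed, levels $c-1,c,c+1$ hold $F(p,q-1)$, $F(p-1,q-1)$ and $F(p-1,q)$. Indeed, each of these three positions is either the last processed cell of $Q$ on its level, or a boundary position whose level is still unchanged. By (1), level $c$ then receives $F(p,q)$. ∎

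### 3.3 A small network for the past of each box

For a box $B=(i_0,i_1]\times(j_0,j_1]$, let
$$I_B=[l_B,r_B]=[\lambda(i_1,j_0),\ \lambda(i_0,j_1)].$$
The gates of $B$ have levels strictly inside $I_B$, so they read and write only levels in $I_B$.

We define a network $\mathcal S_B$ on $I_B$ for every box. At the root it is empty. For a child $C$ of $B$, define a network on $I_B$ by
$$\mathcal A_C=\begin{cases}\mathcal S_B&\text{if }C=B_0,\\ \mathcal S_B\text{ followed by the gates of }B_0&\text{if }C=B_1.\end{cases}$$
Let $\mathcal S_C$ be the restriction of $\mathcal A_C$ to $I_C$ given by Lemma 2.

**Lemma 4.** $\mathcal S_B$ has $O(|B|)$ gates and canonical sources.

*Proof.* The number of wires is the height of $B$ plus its width. If the height is less than $m$, the two differ by a factor of at most two, and Lemma 2(1) applies.

For boxes of height $m$, we show by induction that all gates of $\mathcal S_B$ have level below $l_B+m$. Let $C$ be a child of $B$ of height $m$. Then $l_C\ge l_B$. If $C=B_1$, the gates of $B_0$ have level below $r_{B_0}=l_C+m$. So Lemma 2(3) applies with $\kappa=m$. It continues the induction and gives at most $\binom m2\le|C|$ gates. ∎

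Let $\alpha$ be a cell preceding the box $B$. Start from $V_{\lambda(\alpha)}$ and apply the gates from $\alpha$ up to, but excluding, the first gate of $B$. Let $G_{\alpha,B}$ be the resulting profile, restricted to $I_B$.

**Lemma 5.** There are a canonical source $\sigma$ of $\mathcal S_B$ and an integer $o$ such that
$$G_{\alpha,B}=H^{\mathcal S_B}_\sigma+o.\tag{3}$$

*Proof.* We use induction down the tree. No cell precedes the root. Let $C$ be a child of $B$, and let $\alpha$ precede $C$.

If $\alpha$ precedes $B$, take $(\sigma,o)$ from (3) and regard $\sigma$ as a source of $\mathcal A_C$. Otherwise $C=B_1$ and $\alpha\in B_0$. Then take $o=0$, and let $\sigma$ be the source of $\mathcal A_C$ at level $\lambda(\alpha)$ just before gate $\alpha$.

In both cases, on $I_C$,
$$G_{\alpha,C}=H^{\mathcal A_C}_\sigma+o=H^{\mathcal S_C}_{\varphi(\sigma)}+\omega(\sigma)+o.\qquad∎$$

### 3.4 The oracle

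For every child $C$ of a box $B$, tabulate $(\varphi,\omega)$ on the canonical sources of $\mathcal S_B$. If $C=B_1$, also tabulate it on the sources given by the cells of $B_0$. For each single cell, store the $O(1)$ output profiles of its network.

By Lemmas 2 and 4, this costs $O(|B|)$ per box. The total is $O(N)$ per depth and $O(N\log N)$ overall.

A query with $\alpha=\beta$ is a membership test. Otherwise, descend from the smallest box containing both cells to the leaf $\beta$. Maintain the pair $(\sigma,o)$ of (3), using one lookup per step as in the proof of Lemma 5. At the leaf, apply gate $\beta$ and read off the answer by Lemma 3. This proves Theorem 1 for $b=2$.

For general $b$, put $g=\lfloor\log_2b\rfloor$. Take each box $B$ whose depth is divisible by $g$, and each descendant $C$ at most $g$ generations below it. Tabulate the pair reached at $C$ from every canonical source of $\mathcal S_B$, and from every cell of $B$ that precedes $C$. This table is computed from the one for the parent of $C$ in $O(|B|)$ time. Each $B$ has $O(b)$ such descendants, so the total is $O(bN\log_bN)$.

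Also store the rank of every cell in the order. Its leading bits identify the boxes containing the cell. A query starts at the deepest common box whose depth is divisible by $g$, and descends $g$ generations per lookup. It takes $O(\log_bN)$ time. ∎

## 4. Proof of Theorem 2

We group the sources of each $\mathcal S_B$ into tiles and store only the boundaries of the tiles. Assume that $t$ is a power of two. Stop the recursion at the $t\times t$ boxes, which we call *blocks*.

### 4.1 Rims

The *rim* of a rectangle of sources $R=[s_1,s_2]\times[a_1,a_2]$ consists of its sources with $s=s_2$ or $a\in\{a_1,a_2\}$.

**Lemma 6.** For every $\sigma\in R$,
$$H_\sigma=\min_{z\in\operatorname{rim}R}(\delta_z+H_z),\qquad\text{where }\delta_z=\max_e\,(H_\sigma(e)-H_z(e)).$$

*Proof.* Expanding (2) until the rim is reached writes $H_\sigma$ as a minimum of terms $\gamma+H_z$ with $z$ on the rim. Each term is at least $H_\sigma$, so $\gamma\ge\delta_z$. On the other hand, $\delta_z+H_z\ge H_\sigma$ for every $z$. ∎

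List the rim in the order $(s_1,a_1),\dots,(s_2,a_1),\dots,(s_2,a_2),\dots,(s_1,a_2)$. Identify $(s-1,a)$ with $(s,a)$ whenever $c_s\ne a$. By Lemma 1, the output sets of consecutive members differ in at most two wires. Both the identifications and this bound remain valid when gates are appended to the network.

### 4.2 Tiles

Consider $\mathcal S_B$, with $L$ gates on $[l,r]$. Choose a residue class modulo $t$ that contains the levels of at most $L/t$ gates. *Mark* the levels in this class, and also $l$ and $r$.

Consecutive marked levels $a_1<a_2$ bound a *band*. Cut each band in time after every $t$ gates at levels $a_1$ or $a_2$. The resulting rectangles, which share their boundaries, are the *tiles*. Their number is
$$O\big(1+(r-l)/t+L/t^2\big)=O(|B|/t^2),$$
and each rim has $O(t)$ members. We store three kinds of data, in $O(|B|/t)$ words altogether.

**(a) Supports.** The *support* of a tile is the set of labels that occupy a position in $(a_1,a_2]$ in some $\pi_s$ with $s_1\le s\le s_2$. It has at most $2t$ elements, because a new label enters only at a gate of level $a_1$ or $a_2$. Every other label stays on one side of the band. So all output sets of the tile agree outside the support.

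Store the sorted support, the bits of the first rim member on it, and the changes between consecutive rim members.

**(b) Finding a tile.** Write $\Sigma P$ for the sum of the elements of $P$. By Lemma 1, $\Sigma P_{s,a}$ is nonincreasing in $s$, and it strictly decreases whenever the set changes. For each tile, store $\Sigma P_{s_1,a}$ and $\Sigma P_{s_2,a}$ for all $a\in[a_1,a_2]$.

Suppose we know $|P|$ and $\Sigma P$ for some output set $P$. Its level is $a=l+|P|$. Binary search in a band containing $a$ finds a tile with $\Sigma P_{s_1,a}\ge\Sigma P\ge\Sigma P_{s_2,a}$. By the monotonicity just stated, this tile contains a source with output set $P$.

**(c) Membership at marked levels.** For each marked level $a$, store in sorted order the pairs $(e,s)$ such that $e$ lies in exactly one of $P_{s-1,a}$ and $P_{s,a}$. There are $O(L/t)$ pairs in all. Since $P_{L,a}=(l,a]$, membership of $e$ in $P_{s,a}$ is determined by the parity of the number of pairs $(e,s')$ with $s'>s$. It can therefore be tested in $O(\log N)$ time.

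### 4.3 One step of a query

A *jump* of a function $f$ is a wire $e$ with $f(e-1)\ne f(e)$. We represent a function with few jumps by its last value and the sorted list of its jumps and their sizes.

The *state* of a query at box $B$ consists of:

- a source $\eta$ of $\mathcal S_B$ at a marked level, together with $|P_\eta|$ and $\Sigma P_\eta$;
- the function $\Delta=G_{\alpha,B}-H_\eta$, which will have $O(t)$ jumps.

We pass to a child $C$ in two stages.

**Stage 1: express the profile through a rim.** By Lemma 5, $G_{\alpha,B}=H_\sigma+o$ for some $\sigma$. Here $o=\Delta(r_B)$, and the jumps of $\Delta$ list the differences between $P_\sigma$ and $P_\eta$. So we know $|P_\sigma|$ and $\Sigma P_\sigma$.

Use (b) to find a tile $R$ containing a source with this output set. Use (c) and $\Delta$ to determine $P_\sigma$ on the support of $R$. For each rim member $z$, the function $G_{\alpha,B}-H_z$ has jumps only on the support, so (a) gives its maximum $\delta_z$ in $O(t)$ time. By Lemma 6,
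$$G_{\alpha,B}=\min_z\big(\delta_z+H^{\mathcal S_B}_z\big).$$
Gates commute with minima and shifts, so
$$G_{\alpha,C}=\min_z\big(\delta_z+H^{\mathcal A_C}_z\big)\quad\text{on }I_C.\tag{4}$$

**Stage 2: transfer to the child.** Let $z_0,\dots,z_q$ be the rim. The proof of Lemma 2 maps $z_0$ to a source $(s',a')$ of $\mathcal S_C$. Let $\eta'=(s',a'')$, where $a''$ is the largest marked level of $\mathcal S_C$ with $a''\le a'$.

On $I_C$, the function $H^{\mathcal A_C}_{z_0}-H^{\mathcal S_C}_{\eta'}$ has fewer than $t$ jumps. Each function $H^{\mathcal A_C}_{z_i}-H^{\mathcal A_C}_{z_{i-1}}$ has at most two. For every pair $(R,C)$, we store these functions, along with $\eta'$, $|P_{\eta'}|$ and $\Sigma P_{\eta'}$, in a *transfer record* of $O(t)$ words.

All the functions $H^{\mathcal A_C}_{z_i}-H^{\mathcal S_C}_{\eta'}$ have their jumps in one set of at most $t+2q$ wires. By (4), the same is true of $G_{\alpha,C}-H^{\mathcal S_C}_{\eta'}$, and we compute this function in $O(t^2)$ time. This gives the state at $C$. The bound $t+2q$ does not depend on the previous state, so the number of jumps does not grow during the descent.

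One step takes $O(t^2+t\log N)$ time.

### 4.4 The ends of a query, and the total cost

If $\alpha$ and $\beta$ lie in the same block, use dynamic programming. Otherwise let $B$ be their smallest common box, let $C=B_1$, and let $A\subseteq B_0$ be the block containing $\alpha$.

Apply the gates from $\alpha$ to the end of $A$ to $V_{\lambda(\alpha)}$, obtaining a profile $G$. Apply Lemma 6 to the network consisting of the gates of $A$, with level range $I_A$. No gate has level $l_A$ or $r_A$, so
$$G=\min_{a\in I_A}(\delta_a+V_a),\qquad\delta_a=\max(G-V_a).$$
Each $G-V_a$ has no jumps outside $I_A$, so all the coefficients are found in $O(t^2)$ time.

This is a representation of the form (4). Its $2t+1$ sources lie just after $A$ in $\mathcal A_C$. We store a transfer record for every such pair $(A,C)$, and Stage 2 then gives the first state.

At the block containing $\beta$, recover the whole profile from $\Delta$ and $2t$ membership tests. Then run the gates of the block up to $\beta$. The total query time is $O(t^2\log N+t\log^2N)$.

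Each depth has $O(N/t^2)$ tiles and transfer records. So the space is $O((N/t)\log N)$, which also covers the strings.

All data for $B$ and its children are read from a constant number of backward runs. During these runs we maintain prefix sums of the permutations, at $O(1)$ cost per gate. Each tile or record takes a further $O(t^2)$ time, and the lists in (c) are radix sorted. This is $O(|B|)$ per box and $O(N\log N)$ overall. ∎

## 5. Proof of Theorem 3

We build a grid whose shortest paths are digital rays, in the spirit of [CPS12], and hide bits along them. The counting argument uses parallel queries, as in Pătraşcu [P11], and cell sampling [PTW10, L12]. Notation in this section is independent of the earlier sections, and logarithms are to base 2.

Assume that $N$ is large. Put $\rho=Sw/N$, so that $\rho\ge w\ge\log N$, and let $b=\lceil\rho\rceil^8$. Let $d$ be the largest positive integer for which $T=db^d$ satisfies $6T^2\le N$. If there is none, the claimed bound is a constant and is trivial. Otherwise $d=\Theta(\log N/\log\rho)$ and $d\le\log N$. We show that more than $d/10$ probes are needed.

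### 5.1 The graph

The vertices are the pairs $(i,j)\in[0,2T]\times[0,T]$. There are horizontal edges $(i,j)\to(i,j+1)$ and diagonal edges $(i,j)\to(i+1,j+1)$.

Take a complete $b$-ary tree whose leaves have height 1 and whose root has height $d$. Divide the columns $0,\dots,T-1$ into consecutive *phases*, one for each node, in postorder. A phase of height $h$ has $b^h$ columns. If $j$ is its $q$-th column, where $1\le q\le b^h$, set $\theta_j=qb^{d-h}$.

The input is an arbitrary bit $\xi(i,j)$ for every vertex with $j<T$. The edges leaving $(i,j)$ have these weights:

- the horizontal edge has weight $2+(2T+1)\theta_j$;
- the diagonal edge has weight $2+\xi(i,j)-\xi(i+1,j+1)$, with the last term omitted if $j$ is the last column of its phase.

A *start* is a vertex $(i,j)$ such that $i<T$ and $j$ is the first column of a leaf phase. There are $M=Tb^{d-1}$ starts.

For a start $s$ and $p\in[0,b^d)$, the *ray* $(s,p)$ runs from $s$ to column $T$. It takes the horizontal edge exactly when $\theta_j\le p$. Its endpoint does not depend on $\xi$.

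**The ray is a shortest path.** Any other path with the same ends has equally many horizontal edges, in a different set of columns. Its sum of $\theta_j$ over those columns is therefore larger by at least one. This costs at least $2T+1$, whereas the $\xi$-terms of two paths differ by at most $2T$.

Let $p_h=\lfloor p/b^{d-h}\rfloor$ be the number formed by the first $h$ base-$b$ digits of $p$. In a phase of height $h$, the ray takes $p_h<b^h$ horizontal edges and then only diagonal edges. Call the vertex at which these diagonal edges begin its *turn* in that phase. The $\xi$-terms telescope within each phase. So the distance between the ends of a ray reveals the sum of $\xi$ over its turns.

This graph covers all the variants in the theorem:

- The endpoints of the rays lie on the outer face.
- For undirected graphs, add $N^2$ to every weight. Shortest paths between the ends of a ray then move only from left to right.
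- For edit distance, take strings of lengths $2T$ and $T$ with all letters distinct. Horizontal weights are insertion costs, diagonal weights are substitution costs, and deletions cost $N^2$.

### 5.2 Batches of rays

The first phase of height $h$ met by the ray $(s,p)$ belongs to the height-$h$ ancestor of the leaf of $s$. All earlier phases on the ray have smaller height. So the row in which the ray enters this phase depends only on $s$ and $p_{h-1}$.

Call the triple (phase, entry row, $p_{h-1}$) the *$h$-entry* of the ray. The turn in this phase determines the $h$-entry and the $h$-th digit of $p$, and is determined by them.

A *batch* chooses one value of $p$ for every start. It is *good* if, for all $h$, every $h$-entry is shared by fewer than $\mu=\lceil\log N\rceil+2$ of its rays.

**Lemma 7.** At least half of the $b^{dM}$ batches are good.

*Proof.* Fix an $h$-entry. Its phase has $b^{h-1}$ leaves in its subtree, and at most one start at each of these leaves can produce the entry. In a uniformly random batch, such starts produce it independently, each with probability $b^{-(h-1)}$. So the probability that at least $\mu$ of them do is at most $1/\mu!\le1/(2N)$. There are at most $N$ entries over all heights, and a union bound finishes the proof. ∎

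### 5.3 Encoding

Suppose that every query makes at most $\tau\le d/10$ probes. Then $\tau M\le T^2\le S$.

Maximality of $d$ gives $N<24db^3M$. Since $S=\rho N/w$ and $d\le w$, we get $eS/M\le66\rho b^3\le b^4$. Hence
$$\binom S{\tau M}\le b^{4\tau M}.$$

Fix $\xi$. Each batch probes at most $\tau M$ cells. By averaging, there is a set $C$ of $\tau M$ cells for which the family $\mathcal F$ of good batches probing only $C$ satisfies
$$|\mathcal F|\ge\tfrac12b^{dM-4\tau M}\ge b^{dM/2}.$$
By simulating queries, one can recover $\mathcal F$ and the answers to all its queries from the addresses and contents of $C$.

Arrange $\mathcal F$ in a trie of depth $d$, in which the $h$-th step specifies the $h$-th digits of all $M$ rays. Some node, say at depth $h-1$, has at least $b^{M/2}$ children. Let $D_s$ be the set of $h$-th digits taken by start $s$ below this node. Then $\prod_s|D_s|\ge b^{M/2}$, and the inequality of arithmetic and geometric means gives
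$$\sum_s|D_s|\ge M\sqrt b.$$

The node fixes the $h$-entry of every start. Each pair consisting of a start $s$ and a digit in $D_s$ thus gives a turn. By goodness, fewer than $\mu$ pairs give the same turn. So there is a set $Z$ of exactly $\lceil M\sqrt b/\mu\rceil$ vertices, each of which is the first height-$h$ turn of a ray that can be answered from $C$. Choose the node, $Z$ and these rays by a fixed rule depending only on $\mathcal F$.

Encode $\xi$ by the set $C$, its contents, and the bits of $\xi$ outside $Z$. The decoder finds $Z$ and recovers its bits in decreasing order of column. For $z\in Z$, the chosen ray reveals $\xi(z)$ plus the bits at its other turns. Those turns lie either in phases of other heights, and so outside $Z$, or in later columns. Their bits are already known.

The encoding is therefore injective, which forces
$$M\sqrt b/\mu\le\tau M(w+4\log b).$$
For large $N$ we have $\sqrt b\ge\rho^4$, $\mu\le2\rho$, $\tau\le\rho$ and $w+4\log b\le2\rho$. It follows that $\rho^4\le4\rho^3$, which contradicts $\rho\ge\log N$. ∎

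## 6. Proof of Theorem 4

We use two known results.

- **Recursive divisions [KMS13].** Fix a geometrically increasing sequence of values $r$, starting at a sufficiently large constant. A triangulation with $N$ vertices has nested divisions of its faces into $O(N/r)$ connected regions. Each region has $O(r)$ vertices, of which $O(\sqrt r)$ are shared with other regions. It has $O(1)$ *holes*, meaning faces that are not faces of the whole graph.
- **Facial patterns [FMW26, Theorem 1].** Let $s_1,\dots,s_k$ be a facial walk of a connected unweighted undirected plane graph. As $u$ ranges over all vertices, the vector $(\operatorname{dist}(u,s_i))_i$ takes $O(k^2)$ values up to an additive constant.

First we triangulate without changing distances. Inside a face of length $f$, draw $f$ nested cycles of length $f$. Join the $i$-th vertex of each cycle to vertices $i$ and $i+1$ of the preceding cycle, or of the facial walk for the first cycle. Join the innermost cycle to a new apex. Paths avoiding the apex project to the facial walk without getting longer, and paths through the apex are too long to be shortcuts. The size grows by a constant factor.

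Take recursive divisions with ratio $b$. For a region $R$, call two vertices $u,u'$ of the whole graph *equivalent* if $\operatorname{dist}(u,\cdot)-\operatorname{dist}(u',\cdot)$ is constant on $R$.

There are $O(r)$ equivalence classes. The vertices of $R$ contribute $O(r)$, and every other vertex lies in a hole. All vertices on the boundary of a hole are shared with other regions, so by planarity its boundary walk has length $O(\sqrt r)$. Cut the hole out along this walk, duplicating repeated vertices, so that the walk becomes the outer face of a disc. A path from the hole to $R$ must first reach the walk. So the distances to the walk within the disc determine the distances to $R$, and the facial pattern bound gives $O(r)$ classes per hole.

Vertices that are equivalent for a region are equivalent for each of its children. Choose a representative of every class. For each child and each class of its parent, store the corresponding class of the child and the offset between the two representatives. This takes $O(N/r)\cdot O(br)=O(bN)$ words per division. At the root, store the class and offset of every vertex. In the constant-size regions, store the distances from the representatives explicitly.

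To find $\operatorname{dist}(u,v)$, follow the class of $u$ down a chain of regions containing $v$, adding the offsets. This takes $O(\log_bN)$ lookups. ∎

## 7. Open problems

It remains open whether arbitrary weights allow $\tilde O(N)$ space together with $\tilde O(1)$ query time [LP21]. For unit costs, we do not know whether $\tilde O(N)$ space allows constant query time. We also do not know whether the $t^2$ in Theorem 2 is necessary.

## References

- [CGMW19] P. Charalampopoulos, P. Gawrychowski, S. Mozes, O. Weimann. Almost optimal distance oracles for planar graphs. STOC 2019. arXiv:1811.01551.
- [CGMW21] P. Charalampopoulos, P. Gawrychowski, S. Mozes, O. Weimann. An almost optimal edit distance oracle. ICALP 2021. arXiv:2103.03294.
- [CPS12] T. Christ, D. Pálvölgyi, M. Stojaković. Consistent digital line segments. Discrete Comput. Geom., 2012.
- [FMW21] V. Fredslund-Hansen, S. Mozes, C. Wulff-Nilsen. Truly subquadratic exact distance oracles with constant query time for planar graphs. ISAAC 2021. arXiv:2009.14716.
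- [FMW26] V. Fredslund-Hansen, S. Mozes, O. Weimann. A tight bound for facial distance patterns in planar graphs. arXiv:2608.07187.
- [KMS13] P. Klein, S. Mozes, C. Sommer. Structured recursive separator decompositions for planar graphs in linear time. STOC 2013.
- [KT09] P. Krusche, A. Tiskin. String comparison by transposition networks. arXiv:0903.3579.
- [L12] K. G. Larsen. Higher cell probe lower bounds for evaluating polynomials. FOCS 2012.
- [LP19] J. Li, M. Parter. Planar diameter via metric compression. STOC 2019.
- [LP21] Y. Long, S. Pettie. Planar distance oracles with better time-space tradeoffs. SODA 2021. arXiv:2007.08585.
- [LZ98] B. Leclerc, A. Zelevinsky. Quasicommuting families of quantum Plücker coordinates. Amer. Math. Soc. Transl. Ser. 2, 181, 1998.
- [MP80] W. Masek, M. Paterson. A faster algorithm computing string edit distances. J. Comput. Syst. Sci., 1980.
- [MP26] S. Mozes, D. Prigan. Distances in planar graphs are almost for free! arXiv:2603.26313.
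- [P11] M. Pătraşcu. Unifying the landscape of cell-probe lower bounds. SIAM J. Comput., 2011.
- [PTW10] R. Panigrahy, K. Talwar, U. Wieder. Lower bounds on near neighbor search via metric expansion. FOCS 2010.
- [S19] Y. Sakai. A substring-substring LCS data structure. Theoret. Comput. Sci., 2019.
- [S22] Y. Sakai. A data structure for substring-substring LCS length queries. Theoret. Comput. Sci., 2022.
- [T07] A. Tiskin. Semi-local string comparison: algorithmic techniques and applications. arXiv:0707.3619.
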